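\documentclass[11pt,letterpaper]{amsart}

\usepackage{amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Av}{\mathbb E}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sur}{Sur}

\title[Cohen--Lenstra at the defining characteristic]
{The Cohen--Lenstra mean for quadratic function fields at the defining characteristic}
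\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p$ be an odd prime, and fix $q=p^r$ with $r\ge800$. We prove that the
$p$-torsion in class groups of quadratic extensions of $\F_q(x)$ has average
size $2$ for imaginary fields and $1+1/p$ for real fields, as the
Cohen--Lenstra heuristics predict, with a power-saving error term. For
imaginary fields and large $r$, we also show that the size of the
$p$-torsion is uncorrelated with the moments at the other odd primes. With
the theorem of Landesman and Levy, this determines the $H$-moment for every
abelian group $H$ of odd order not divisible by $p^2$. In particular, a
positive proportion of these fields have class number prime to the
characteristic.
\end{abstract}
\maketitle

\section{Introduction}

The class group of a quadratic extension of $\F_q(x)$ is governed by the
Frobenius fixed classes in the cohomology of a double cover of $\PP^1$. At
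odd primes $\ell$ other than the characteristic $p$, large monodromy gives
the distribution of these classes as $q\to\infty$. This is due to Achter
\cite{Ach}, and Xia and Xu \cite{XX} extended the statement for
$\ell$-torsion to double covers of $\PP^n$ branched along hyperplanes. The
Cohen--Lenstra heuristics \cite{CL} concern the harder limit in which $q$ is
fixed and the genus grows. Ellenberg, Venkatesh and Westerland \cite{EVW}
approached that limit through the homology of Hurwitz spaces. Landesman and
Levy \cite{LL} then computed each moment of odd order prime to $p$, for all
sufficiently large fixed $q$.

These methods exclude $\ell=p$, because the relevant Hurwitz spaces no longer
have good reduction. Cais, Ellenberg and Zureick-Brown \cite{CEZB} proposed a
model for this case, and Garton, Thunder and Weir \cite{GTW} studied
$a$-numbers of hyperelliptic curves in characteristic three. The recent
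survey \cite[\S3]{Ell} describes the $p$-part of the class group as ``mostly
mysterious''. We know of no moment of it that had been computed over a fixed
finite field for any $p\ge5$.

We prove the analogue of the Davenport--Heilbronn theorem \cite{DH} for this
missing prime, in every odd characteristic.

\noindent\textbf{Conventions.}
Throughout, $p$ is an odd prime, $q=p^r$, $k=\overline{\F}_q$, and $d\ge3$.
We put
\[
e=\frac{p-1}2,\qquad g=\lfloor d/2\rfloor,\qquad
\varepsilon=2g+2-d\in\{1,2\}.
\]
Let $\mathcal P$ be the scheme of monic squarefree polynomials of degree $d$,
and let $\Av_d$ denote the average over its $q^d-q^{d-1}$ rational points.
For $f\in\mathcal P(\F_q)$, let $\Cl_f$ be the ideal class group of
$\F_q[x,\sqrt f]$. The field $\F_q(x,\sqrt f)$ is imaginary for odd $d$ and
real for even $d$. Implied constants may depend on $q$ and on the group $H$
below, but never on $d$. Dimensions are taken over $k$, and the degree of a
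closed subset of affine space is the sum of the degrees of its irreducible
components.

\begin{theorem}\label{thm:main}
For every odd prime $p$ and every power $q$ of $p$,
\[
\Av_d\,\#\Cl_f[p]=O\bigl(p^{19d}q^{-d/40}\bigr)+
\begin{cases}
2,&d\text{ odd},\\
1+1/p,&d\text{ even}.
\end{cases}
\]
If $q=p^r$ with $r\ge800$, the error is $O(p^{-d})$.
\end{theorem}

The two constants are those of Cohen and Lenstra. The bound on $r$ does not
depend on $p$, and we have not tried to optimize it. The heuristics also
predict that different primes behave independently. Our second result
confirms this for the same statistic.

\begin{theorem}[Independence from the other primes]\label{thm:independence}
For every finite abelian group $H$ of odd order there is a constant $C(H)$
such that, for every odd $p\nmid\#H$, every power $q$ of $p$, and odd $d$,
\[
\Av_d\bigl[(\#\Cl_f[p]-2)\,\#\Hom(\Cl_f,H)\bigr]
=O\bigl(p^{C(H)d}q^{-d/40}\bigr).
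\]
\end{theorem}

Both theorems follow from Theorem~\ref{thm:weighted}. Together with
\cite{LL}, they give the imaginary moments for all abelian groups of odd
order not divisible by $p^2$ (Corollary~\ref{cor:moments}). They also show
that, asymptotically, a proportion at least $1-1/(p-1)$ of imaginary fields
have class number prime to $p$ (Corollary~\ref{cor:indivisibility}). We do
not obtain the full distribution: groups of order divisible by $p^2$, and
small $r$, remain open.

The proof stays in characteristic $p$. An unramified Artin--Schreier cover of
$y^2=f$ corresponds to a class $u\in H^1(\PP^1,\mathcal O(-g-1))$ satisfying
$f^eu^p=u$. We fix $u$ and view this as $g$ equations in the coefficients of
$f$. For most $u$, we show that all fibers of $f\mapsto f^eu^p$ contain
nearly the same number of squarefree polynomials. The comparison of fibers
uses vanishing cycles, in the manner of Katz \cite{KatzSing} and Sawin
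\cite{SawinShort,SawinWaring}.

The central difficulty is to bound the singularities of these fibers at
infinity, including their failure to be transverse to the discriminant. We
replace $f^e$ by a minimal divisor that annihilates $u^p$. Minimality forces
the derivative with respect to each root to be an evaluation functional, and
such functionals are independent. One step differentiates a relation modulo
$p$-th powers, a device familiar from the study of $F$-singularities
\cite{BS}.

Section~\ref{sec:covers} describes the covers to be counted.
Sections~\ref{sec:transversality} and~\ref{sec:lefschetz} prove the
transversality criterion and the comparison of fibers.
Section~\ref{sec:main} proves the two theorems, and
Section~\ref{sec:consequences} derives the corollaries.

\section{The covers}\label{sec:covers}

\subsection{Artin--Schreier covers}

Let $S=k[x_0,x_1]$, let $S_n$ be its space of forms of degree $n$, and put
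\[
T=S_{x_0x_1}/(S_{x_0}+S_{x_1})=\bigoplus_{n\ge2}T_n,\qquad
T_n=H^1(\PP^1,\mathcal O(-n)).
\]
The monomials $x_0^{-a}x_1^{-b}$ with $a,b\ge1$ and $a+b=n$ form a basis of
$T_n$. Multiplication identifies $T_n$ with the dual of $S_{n-2}$. We shall
use the following immediate facts.
\begin{enumerate}
\item The map $u\mapsto u^p$ from $T_n$ to $T_{pn}$ is injective.
\item The kernel on $T_n$ of a nonzero form $s$ has dimension at most
$\deg s$.
\item Let $L_z$ be a linear form vanishing at $z\in\PP^1$. Its kernel on
$T_n$ is spanned by evaluation at $z$, which we denote by $\delta_z$. Any
$n-1$ or fewer of the $\delta_z$, for distinct points $z$, are linearly
independent. Multiplication by a form not vanishing at $z$ sends $\delta_z$
to a nonzero multiple of $\delta_z$, whenever the target space is nonzero.
\end{enumerate}

Let $V=T_{g+1}$, regarded as an affine space of dimension $g$ over $\F_q$.
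Let $B$ be the space of polynomials of degree at most $d$, and let
$U\subset B$ consist of those that are squarefree of degree exactly $d$.
For $f\in B$ we always write
\[
F=x_0^{2g+2}f(x_1/x_0)\in S_{2g+2}.
\]
This form is divisible by $x_0^\varepsilon$, where $x_0$ vanishes at
$\infty$. For $u\in V$ define
\[
\Phi_u\colon B\longrightarrow V,\qquad \Phi_u(f)=F^eu^p.
\]
The map $\Phi_u$ is homogeneous of degree $e$.

\begin{proposition}\label{prop:artin-schreier}
For $f\in\mathcal P(\F_q)$ and $t\in\F_q^\times$,
\[
\#\{u\in V(\F_q)\mid\Phi_u(t^2f)=u\}=p^{\varepsilon-1}\,\#\Cl_f[p].
\]
\end{proposition}

\begin{proof}
The substitution $u\mapsto tu$ reduces us to $t=1$. Put $A=\F_q[x]$,
$A_\infty=\F_q((1/x))$ and $y=\sqrt f$. By class field theory \cite{Ros},
$\Hom(\Cl_f,\F_p)$ classifies the unramified $\F_p$-covers of
$\operatorname{Spec}A[y]$ that split above $\infty$. With $\wp(v)=v^p-v$, it
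is therefore the kernel of
\[
A[y]/\wp A[y]\longrightarrow A_\infty[y]/\wp A_\infty[y],
\]
where $A_\infty[y]=A_\infty\otimes_AA[y]$. The involution $y\mapsto-y$ acts
on $\Cl_f$ by $-1$, so only the negative eigenspaces contribute. On them,
$\wp(vy)=\lambda(v)y$ with $\lambda(v)=f^ev^p-v$. The snake lemma gives an
exact sequence
\[
0\to\ker\lambda|_A\to\ker\lambda|_{A_\infty}\to
\ker\lambda|_{A_\infty/A}\to\Hom(\Cl_f,\F_p)\to0.
\]
A nonzero solution of $\lambda(v)=0$ satisfies $(v^2f)^e=1$. There is none in
$A$, and none in $A_\infty$ for odd $d$. For even $d$, the kernel on
$A_\infty$ is $\F_pf^{-1/2}$.

Finally, $v\mapsto f^ev^p$ strictly lowers degrees on $x^{-g-1}\F_q[[1/x]]$,
so $\lambda$ is bijective on this subgroup. The quotient of $A_\infty/A$ by
it is $V(\F_q)$, on which $\lambda(u)=\Phi_u(f)-u$.
\end{proof}

We call $u$ \emph{special} if $u=0$, or if $d$ is even and
$u\in k\delta_\infty$. For even $d$ and $\delta_\infty=x_0^{-1}x_1^{-g}$, one
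has $\Phi_{c\delta_\infty}(t^2f)=c^pt^{p-1}\delta_\infty$. Thus exactly
$p^{\varepsilon-1}$ of the solutions in
Proposition~\ref{prop:artin-schreier} are special.

\subsection{Torsion covers}\label{subsec:torsion}

Fix $H=\prod_{i=1}^m\Z/n_i\Z$ of order prime to $2p$. If $d$ is even, we
require $H$ to be trivial. Let $J$ be the Jacobian of the family $y^2=f$ over
$\mathcal P$, and put
\[
E=J[n_1]\times_{\mathcal P}\dots\times_{\mathcal P}J[n_m],
\]
with $E=\mathcal P$ for trivial $H$. This is a finite \'etale cover of
$\mathcal P$. Since $\Cl_f=J_f(\F_q)$ for odd $d$,
\[
w(f):=\#E_f(\F_q)=\#\Hom(\Cl_f,H)\le(\#H)^{2g}.
\]
Define a finite \'etale cover
\[
\varphi\colon\widetilde U=\Gm\times E\longrightarrow U,\qquad
\varphi(t,\alpha)=t^2f\quad\text{for }\alpha\in E_f.
\]

\begin{lemma}\label{lem:tame}
Let $K\supset\F_q$ be a henselian discretely valued field. If $f\in U(K)$
splits into linear factors over $K$, then $\varphi^{-1}(f)$ is tamely
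ramified over $K$.
\end{lemma}

\begin{proof}
Adjoining a square root is tame, so it suffices to treat the Jacobian. Its
$2$-torsion is rational over $K$, so its $4$-torsion is rational over an
extension of $2$-power degree. Over that extension it has semistable
reduction, by Raynaud's criterion \cite[Exp.~IX, 4.7]{SGA7}. Inertia then
acts unipotently on each Tate module $T_\ell$ with $\ell\ne p$. Hence wild
inertia acts trivially.
\end{proof}

For $u,\xi\in V(\F_q)$ put
\[
\widetilde U_{u,\xi}=(\Phi_u\circ\varphi)^{-1}(\xi),\qquad
N(u,\xi)=\#\widetilde U_{u,\xi}(\F_q),\qquad N=\#\widetilde U(\F_q).
\]
Then $N=(q-1)\sum_fw(f)$. By Proposition~\ref{prop:artin-schreier},
\begin{equation}\label{eq:basic}
(q-1)\,p^{\varepsilon-1}\sum_{f\in\mathcal P(\F_q)}\#\Cl_f[p]\,w(f)
=\sum_{u\in V(\F_q)}N(u,u).
\end{equation}

\begin{lemma}\label{lem:zeta}
The zeta function of $\widetilde U_{u,\xi}$ has at most $M$ zeros and poles,
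counted with multiplicity. Here $M=p^{33d/2+3}$ for trivial $H$, and
$M=p^{C_1d}$ in general, with $C_1$ depending only on $H$.
\end{lemma}

\begin{proof}
For a subscheme of $\A^a$ defined by $b$ equations of degree at most $c$, the
number of zeros and poles is at most $(4c+9)^{a+b}$; see \cite{Bom} or
\cite[Thm.~12]{KatzBetti}.

Suppose first that $H$ is trivial. A monic $f$ is squarefree exactly when
$a_1f+a_2f'=1$ with $\deg a_1<d-1$ and $\deg a_2<d$, and then $a_1,a_2$ are
unique. Including $t$ and $t^{-1}$, we obtain $3d+1$ variables and $2d+g$
equations of degree at most $3e$. Since $12e+9\le p^3$, the bound follows.

Now let $d$ be odd. Every ideal class has a unique representative
$\mathfrak a=(a,y-v)$, where $a$ is monic of some degree $\nu\le g$,
$\deg v<\nu$, and $v^2-f=aa_3$ for a polynomial $a_3$ \cite{Can}. The class
is killed by $n$ exactly when $\mathfrak a^n$ contains a function $\psi_0$
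with a pole of order $n\nu$ at infinity. This function is unique once its
leading coefficient is normalized. Since
$\mathfrak a\overline{\mathfrak a}=(a)$, the condition
$\psi_0\in\mathfrak a^n$ is equivalent to the solvability of
\[
a\psi_i=(y+v)\psi_{i-1}\qquad(1\le i\le n)
\]
in regular functions on the affine curve. The $\psi_i$ are unique and have
poles of order at most $2nd$. For each $\nu$, this adds $O(n^2d)$ variables
and equations of degree at most two, with an absolute implied constant.

Thus, over every finite extension of $\F_q$, the points of
$\widetilde U_{u,\xi}$ are in bijection with those of a disjoint union of
$(g+1)^m$ such affine schemes. The bound follows.
\end{proof}

\section{A transversality criterion}\label{sec:transversality}

In this section we work over $k$. The \emph{height} $\rho(u)$ of $u\in V$ is
the least degree of a nonzero form $s$ with $su=0$.

\subsection{Minimal annihilators}

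A form $G$ is a \emph{minimal annihilator} of $u^p$ if $Gu^p=0$ and no proper
divisor of $G$ has this property. Every nonzero form that annihilates $u^p$
is divisible by a minimal annihilator.

\begin{lemma}\label{lem:minimal}
Let $0\ne u\in V$. Let $G=\prod_zL_z^{n_z}$ be a minimal annihilator of $u^p$
of degree at most $(p-1)(g+1)$, and put $n=p(g+1)-\deg G$.
\begin{enumerate}
\item If $n_z>0$, then $(G/L_z)u^p$ is a nonzero multiple of
$\delta_z\in T_{n+1}$.
\item Either $G=s^p$ for a form $s$ with $su=0$, or at least $n+1$ of the
exponents $n_z$ are prime to $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
The element $(G/L_z)u^p$ is nonzero by minimality and is killed by $L_z$.
This proves (1).

If $p$ divides every $n_z$, then $G=s^p$. In that case $(su)^p=0$, so $su=0$.
Otherwise, choose a derivation $\partial$ of $S$ with constant coefficients
such that $\partial L_z\ne0$ at every root of $G$. It acts on $T$ and kills
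$u^p$. Differentiating $Gu^p=0$ gives
\[
\sum_zn_z(\partial L_z)\,(G/L_z)u^p=0.
\]
By (1), this is a nontrivial linear relation among the $\delta_z$ with
$p\nmid n_z$. Any $n$ of these are independent in $T_{n+1}$, so the relation
has at least $n+1$ terms.
\end{proof}

\subsection{The singular locus}

For a finite point $z$, take $L_z=x_1-zx_0$. Let $z$ be a simple root of
$f\in B$. Moving $z$ while fixing the other roots changes $\Phi_u(f)$, to
first order, by $-e\theta_z$, where
\[
\theta_z=x_0\,(F^e/L_z)\,u^p\in V.
\]

\begin{definition}
A nonzero $f\in B$ is \emph{$u$-transverse} if the vectors $\theta_z$, for
$z$ a finite simple root of $f$, span $V$. Let $\Sigma_u\subset B$ be the
complement of the set of $u$-transverse polynomials, and put
\[
X_u=\Phi_u^{-1}(0),\qquad b_u=\dim(X_u\cap\Sigma_u).
\]
\end{definition}

Simple roots are \'etale-local functions of $f$. Hence transversality is an
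open condition, and $\Sigma_u$ is a closed cone. The map $\Phi_u$ is smooth
outside $\Sigma_u$. Since $d+1-g\le g+2$, it follows that
\begin{equation}\label{eq:dimX}
\dim X_u\le D_u:=\max(g+2,b_u).
\end{equation}

Let $F\in S_{2g+2}$ be any nonzero form. Write $m_z$ for its multiplicities
and $\omega(F)$ for its number of distinct roots, and put
\[
s_F=\prod_zL_z^{\lfloor em_z/p\rfloor}.
\]
Then $s_F^p$ is the largest $p$-th power dividing $F^e$. For $m_z\ge1$ we
have $\lfloor em_z/p\rfloor\le(m_z-1)/2$, so
\begin{equation}\label{eq:sF}
s_F^2\mid F,\qquad \deg s_F\le g+1-\omega(F)/2.
\end{equation}

\begin{proposition}\label{prop:dimension}
Fix $0\ne u\in V$, and consider the nonzero $F\in S_{2g+2}$ with $F^eu^p=0$
and $s_Fu\ne0$.
\begin{enumerate}
\item Those with $\omega(F)=\omega$ form a set of dimension at most
$\omega+1-g$.
\item Those coming from a polynomial in $\Sigma_u$ form a set of dimension at
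most $g/2+2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $F=c\prod_{i=1}^\omega L_{z_i}^{m_i}$ with distinct $z_i$. Choose a
minimal annihilator $G=\prod_iL_{z_i}^{n_i}$ of $u^p$ dividing $F^e$. There
are finitely many possible patterns $(m_i,n_i)_i$, so we may fix one. Put
$\kappa=\deg(F^e/G)$. Since $s_Fu\ne0$, the form $G$ is not a $p$-th power.
By Lemma~\ref{lem:minimal}, at least $g+\kappa+2$ of the $n_i$ are prime
to $p$.

The condition $Gu^p=0$ is an equation in $T_{g+\kappa+1}$ for the points
$z_i$. Choose a linear form $L$ vanishing at none of them, and move $z_i$ by
deforming $L_{z_i}$ in the direction of $L$. The derivative of $Gu^p$ is
$n_iL(G/L_{z_i})u^p$. When $p\nmid n_i$, this is a nonzero multiple of
$\delta_{z_i}$. These vectors span $T_{g+\kappa+1}$, which has dimension
$g+\kappa$. Allowing for the scalar $c$, the forms with our pattern therefore
make up a set of dimension at most
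\begin{equation}\label{eq:pattern}
\omega+1-g-\kappa.
\end{equation}
This proves (1).

Let $\sigma$ be the number of simple roots of $F$. At least $\sigma-\kappa-1$
of them are finite and are not roots of $F^e/G$. At such a root $z$, the
vector
\[
\theta_z=x_0\,(F^e/G)\,(G/L_z)u^p
\]
is a nonzero multiple of $\delta_z$, by Lemma~\ref{lem:minimal}(1). Any $g$
of these vectors span $V$. Thus a non-transverse polynomial has
$\sigma\le g+\kappa$, and so
\[
\omega\le\frac{2g+2+\sigma}2\le g+1+\frac{g+\kappa}2.
\]
Substituting in \eqref{eq:pattern} proves (2).
\end{proof}

The forms with $s_Fu=0$ are controlled on average over $u$. For an integer
$1\le j\le g$, put
\[
Y=\{(u,F)\in V\times S_{2g+2}\mid F^eu^p=0,\ F\in s^2S_{2g+2-2j}
\text{ for some }s\in S_j\},
\]
and let $Y_u$ be its fiber over $u$. We use the B\'ezout inequality, and the
fact that linear projections do not increase degree \cite{Hei}.

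\begin{proposition}\label{prop:Y}
The set $Y$ is closed, $\deg Y\le p^{2d+3}$, and $\dim Y\le2g+3-j/2$.
If $\rho(u)\ge j$, then
\[
b_u\le\max(g/2+2,\ \dim Y_u).
\]
\end{proposition}

\begin{proof}
The forms $s^2F_1$ with $s\in S_j$ make up the cone over the image of a
projective variety, so they form a closed set. This set is the projection of
a graph defined by $2g+3$ cubic equations. The condition $F^eu^p=0$ adds $g$
equations of degree $e+p$. Hence $\deg Y\le3^{2g+3}(2p)^g\le p^{2d+3}$.

The parts of $Y$ with $F=0$ and with $u=0$ have dimensions $g$ and at most
$2g+3-j$. Elsewhere, fix $\omega=\omega(F)\le2g+2-j$. The pairs with
$s_Fu\ne0$ have dimension at most $\omega+1$, by
Proposition~\ref{prop:dimension}(1). For the pairs with $s_Fu=0$, the form
$F$ depends on at most $\omega+1$ parameters and $u$ lies in the kernel of
$s_F$. By \eqref{eq:sF}, they have dimension at most
\[
(\omega+1)+(g+1-\omega/2)\le2g+3-j/2.
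\]

Finally, let $\rho(u)\ge j$ and $0\ne f\in X_u$. If $s_Fu=0$, then
$\deg s_F\ge j$, so $F\in Y_u$ by \eqref{eq:sF}. The remaining points of
$X_u\cap\Sigma_u$ are bounded by Proposition~\ref{prop:dimension}(2).
\end{proof}

\subsection{Classes of small height}

For classes of small height we use a weaker estimate, which holds for every
class that is not special.

\begin{proposition}\label{prop:rank}
Suppose that $u\in V$ is not special, $f\in U$, and $\Phi_u(f)=u$. Then the
differential of $\Phi_u$ at $f$ has rank at least $(g+1-p)/2$.
\end{proposition}

\begin{proof}
We first show that
\begin{equation}\label{eq:height}
p\,\rho(u)\ge g+1.
\end{equation}
Suppose that $su=0$, with $s\ne0$ and $p\deg s\le g$. Put
$\mathcal L=\mathcal O(-g-1)$ and $Z=\operatorname{div}s$. Then $u$ is the
coboundary of a principal part $\beta\in H^0(\mathcal L(Z)/\mathcal L)$. The
principal part $F^e\beta^p-\beta$ lies in $H^0(\mathcal L(pZ)/\mathcal L)$
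and has zero coboundary. Since $H^0(\mathcal L(pZ))=0$, we get
$F^e\beta^p=\beta$.

At a pole $z$ of $\beta$ of order $n\ge1$, this gives $pn-em_z=n$, that is,
$m_z=2n$. The only possible multiple root of $F$ is a double root at
$\infty$, for even $d$. Hence $u$ is special, a contradiction. This proves
\eqref{eq:height}.

Now put $\zeta=x_0^\varepsilon F^{e-1}u^p\in T_{d+g+1}$. Identifying $B$ with
$S_d$, the differential is multiplication by $e\zeta$. Let $a$ be a nonzero
form of least degree $R$ with $a\zeta=0$. The rank of the differential is
$\min(g,R)$. This is clear if $\zeta=0$. Otherwise
$S/\operatorname{Ann}\zeta$ is Gorenstein of socle degree $d+g-1$, so the
rank equals its dimension in degree $g-1$. The ideal is generated by $a$ and
a second form of degree $d+g+1-R>g-1$ \cite[Thm.~1.44]{IK}, which gives the
formula.

We may assume that $R<g$. Apply Lemma~\ref{lem:minimal} to a minimal
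annihilator dividing $ax_0^\varepsilon F^{e-1}$. This product has at most
$R+d+1$ distinct roots, and the integer $n$ of the lemma is at least
$d+g+1-R$. The second alternative in Lemma~\ref{lem:minimal}(2) therefore
gives $R\ge(g+1)/2$.

In the first alternative, $s^p\mid ax_0^\varepsilon F^{e-1}$ with $su=0$. The
form $x_0^\varepsilon F^{e-1}$ has multiplicity less than $p/2$ at each
finite point, and less than $p$ at $\infty$. So at a root of $s$ of
multiplicity $\nu$, the multiplicity of $a$ is at least $p\nu/2$ if the root
is finite, and at least $p(\nu-1)$ otherwise. By \eqref{eq:height},
\[
R\ge\frac p2(\deg s-1)\ge\frac{g+1-p}2.\qedhere
\]
\end{proof}

\section{A Lefschetz type estimate}\label{sec:lefschetz}

We now show that $b_u$ controls the variation of $N(u,\xi)$ with $\xi$. Fix a
prime $\ell\ne p$ and elements $u,\xi\in V(\F_q)$. Let $P$ be the projective
closure of $B$, with homogeneous coordinates $[f:h]$, and put
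\[
W=\{([f:h],\mu)\in P\times\A^1\mid\Phi_u(f)=\mu^{p-1}h^e\xi\}.
\]
Let $\pi\colon W\to\A^1$ be the projection, which is proper. Extend
$\varphi_*\mathbb Q_\ell$ by zero from $U$ to $P$, and let $\mathcal K$ be
the pullback of this sheaf to $W$. For $\mu\in k$, the geometric cohomology
of the fiber is
\begin{equation}\label{eq:fiber}
H^n(W_\mu,\mathcal K)=H^n_c(\widetilde U_{u,\mu^{p-1}\xi},\mathbb Q_\ell).
\end{equation}
Let $\Sigma\subset W$ be the closed subset where $f\in\Sigma_u$.

\begin{lemma}\label{lem:acyclic}
The sheaf $\mathcal K$ is locally acyclic over $\A^1$ on $W\setminus\Sigma$.
\end{lemma}

\begin{proof}
We work over $k$. Let $Q$ be the fiber over $z_{d+1}=\infty$ of the
Fulton--MacPherson compactification for $d+1$ points of $\PP^1$ \cite{FM}. It
is smooth and projective. It contains the space of $d$ distinct ordered
points of $\A^1$ as the complement of a simple normal crossings divisor. It
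is obtained from $(\PP^1)^d$ by blowing up loci where some of the $z_i$
coincide or equal $\infty$.

Consider a point at which each $z_i$ with $i\in I$ is finite and different
from all the other coordinates. None of the centers through this point
involves these $z_i$. Hence $Q$ is locally a product $\A^I\times Q'$, and its
boundary is pulled back from $Q'$.

The variety $P\setminus\{[0:1]\}$ is a line bundle over
$\PP(B)=\operatorname{Sym}^d\PP^1$. Let $P^+$ be its pullback to $Q$. The
inverse image $U^+$ of $U$ in $P^+$ is the complement of a simple normal
crossings divisor, consisting of the boundary of $Q$ and the zero section
$h=0$. The map $U^+\to U$ is finite \'etale.

Put $W^+=(W\setminus\Sigma)\times_PP^+$. At a point of $W^+$, let $I$ index
the finite simple roots of $f$. The partial derivatives of the equation of
$W$ with respect to the $z_i$, $i\in I$, are nonzero multiples of the
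$\theta_{z_i}$, so they span $V$. Hence $W^+$ is locally smooth over the
product of $Q'$, the $h$-line and the $\mu$-line. In particular,
$W^+\to\A^1$ is smooth, and the complement of the inverse image of $U^+$ is a
relative normal crossings divisor.

By Lemma~\ref{lem:tame}, the pullback of $\varphi_*\mathbb Q_\ell$ is tamely
ramified along this divisor. Its extension by zero is therefore locally
acyclic over $\A^1$ \cite[Exp.~XIII, 2.1.11]{SGA7}. The map
$W^+\to W\setminus\Sigma$ is proper, so the derived direct image of this
extension is locally acyclic as well. That direct image contains $\mathcal K$
as a direct summand, since the map is finite \'etale over $U$ and both
complexes vanish elsewhere.
\end{proof}

\begin{proposition}\label{prop:equidistribution}
With $M$ as in Lemma~\ref{lem:zeta}, all $u,\xi\in V(\F_q)$ satisfy
\[
\bigl|N(u,\xi)-q^{-g}N\bigr|\le4Mq^{(D_u+b_u+1)/2}.
\]
\end{proposition}

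\begin{proof}
Write $D=D_u$ and $b=b_u$. Every geometric fiber $W_\mu$ is projective and
meets the hyperplane $h=0$ in $\PP(X_u)$. By \eqref{eq:dimX},
$\dim W_\mu\le D$. In the same way, $\dim(W_\mu\cap\Sigma)\le b$.

Fix $\mu\in k$, and let $\mathcal V$ be the complex of vanishing cycles of
$\mathcal K$ on $W_\mu$. By Lemma~\ref{lem:acyclic}, it is supported on
$W_\mu\cap\Sigma$. The restriction of $\mathcal K$ to any fiber lies in
perverse degrees at most $D$. Nearby cycles preserve this bound
\cite[4.4.2]{BBD}, so it also holds for $\mathcal V$. Therefore
\[
\dim\operatorname{supp}\mathcal H^i(\mathcal V)\le\min(b,D-i).
\]
Since $i+2\min(b,D-i)\le D+b$, we obtain $H^n(W_\mu,\mathcal V)=0$ for
$n>D+b$. It follows that $R^n\pi_*\mathcal K$ is lisse on $\A^1$ for
$n\ge D+b+2$.

Over $\Gm$, the map $(t,\alpha)\mapsto(\mu t,\alpha)$ identifies
$\widetilde U_{u,\xi}$ with $\widetilde U_{u,\mu^{p-1}\xi}$. So the
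restriction of $R^n\pi_*\mathcal K$ to $\Gm$ is pulled back from
$\operatorname{Spec}\F_q$. In the lisse range the same is then true on all of
$\A^1$. By \eqref{eq:fiber}, we have isomorphisms of Frobenius modules
\[
H^n_c(\widetilde U_{u,\xi},\mathbb Q_\ell)\simeq
H^n_c(\widetilde U_{u,0},\mathbb Q_\ell)\qquad(n\ge D+b+2).
\]

These groups cancel in the quotient of the two zeta functions. By Deligne's
theorem \cite[3.3.1]{Del}, the remaining reciprocal zeros and poles have
absolute value at most $q^{(D+b+1)/2}$. By Lemma~\ref{lem:zeta}, there are at
most $2M$ of them. Hence
\[
|N(u,\xi)-N(u,0)|\le2Mq^{(D+b+1)/2}.
\]
This holds for every $\xi$, and the mean of $N(u,\xi)$ over $\xi\in V(\F_q)$
is $q^{-g}N$. The proposition follows.
\end{proof}

\section{Main results}\label{sec:main}

We first record an elementary way to count fibers of large dimension.

\begin{lemma}\label{lem:count}
Let $Z\subset\A^a_k\times\A^c_k$ be closed. Then
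$\#(Z\cap\F_q^{a+c})\le(\deg Z)q^{\dim Z}$. Moreover, for every $n\ge0$,
\[
\#\{u\in\F_q^a\mid\dim Z_u\ge n\}\le(\deg Z)\,q^{\dim Z-n}.
\]
\end{lemma}

\begin{proof}
For the first bound, we may assume that $Z$ is irreducible of positive
dimension. Choose a coordinate that is nonconstant on $Z$. Its $q$ rational
level sets have smaller dimension and degree at most $\deg Z$, so induction
applies.

For the second, choose a general affine subspace $\Lambda\subset\A^c_k$ of
codimension $n$. It meets each of the finitely many fibers being counted, and
$Z\cap(\A^a\times\Lambda)$ has dimension at most $\dim Z-n$. The closure of
the projection of this intersection to $\A^a$ has degree at most $\deg Z$.
Apply the first bound to it.
\end{proof}

\begin{theorem}\label{thm:weighted}
Let $H$ and $w$ be as in Section~\ref{subsec:torsion}. There is a constant
$C$ depending only on $H$, with $C=19$ for trivial $H$, such that
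\[
\sum_{f\in\mathcal P(\F_q)}\#\Cl_f[p]\,w(f)
=(1+p^{1-\varepsilon})\sum_{f\in\mathcal P(\F_q)}w(f)
+O\bigl(p^{Cd}q^{39d/40}\bigr).
\]
\end{theorem}

\begin{proof}
We may assume that $g\ge10$. Put $j=\lfloor g/5\rfloor$, and split the sum
over $u$ in \eqref{eq:basic} into three parts.

\smallskip
\noindent\emph{Special classes.}
These have height less than $j$. By the observation following
Proposition~\ref{prop:artin-schreier}, they contribute exactly
$p^{\varepsilon-1}N$.

\smallskip
\noindent\emph{Other classes of height less than $j$.}
A rational class of height less than $j$ is killed by a nonzero form of
degree $j$ defined over $\F_q$. So there are at most $q^{2j+1}$ such classes.

Let $u$ be one that is not special. The closed set $\Phi_u^{-1}(u)$ has
degree at most $e^g$. By Proposition~\ref{prop:rank}, its components meeting
$U$ have dimension at most $d+1-(g+1-p)/2$. Each fiber of $\varphi$ has at
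most $2(\#H)^{2g}$ points. By Lemma~\ref{lem:count}, the total contribution
of these classes is
\[
O\bigl((\#H)^{2g}p^gq^{2j+d-g/2}\bigr)
=O\bigl((\#H)^dp^{d/2}q^{d-d/20}\bigr).
\]

\smallskip
\noindent\emph{Classes of height at least $j$.}
There are $q^g+O(q^{2j})$ of these. The main terms in
Proposition~\ref{prop:equidistribution} therefore add up to
\[
N+O(Nq^{2j-g})=N+O\bigl((\#H)^dq^{d-3d/10}\bigr).
\]
For the error terms, put $y_u=\dim Y_u$. Proposition~\ref{prop:Y} gives
$b_u\le\max(g/2+2,y_u)$ and $D_u\le\max(g+2,y_u)$. Hence
\begin{align*}
\frac{D_u+b_u+1}2
&\le\max\Bigl(\frac{3g}4+\frac52,\ \frac{g+y_u+3}2,\ y_u+\frac12\Bigr)\\
&\le3+\max\Bigl(g-\frac j4,\ y_u+\frac j4\Bigr).
\end{align*}
Since $0\le y_u\le2g+3$, Lemma~\ref{lem:count} and Proposition~\ref{prop:Y}
give
\[
\sum_{u\in V(\F_q)}q^{y_u}\le(2g+4)\,p^{2d+3}q^{2g+3-j/2}.
\]
Thus the error terms add up to
\[
O\bigl(M\,d\,p^{2d}q^{2g-j/4}\bigr)=O\bigl(Mp^{5d/2}q^{39d/40}\bigr).
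\]

\smallskip
Adding the three parts and inserting the value of $M$ from
Lemma~\ref{lem:zeta}, we obtain
\[
\sum_uN(u,u)=(p^{\varepsilon-1}+1)N+O\bigl(p^{Cd}q^{39d/40}\bigr).
\]
For trivial $H$ we may take $C=33/2+5/2=19$. Now divide \eqref{eq:basic} by
$(q-1)p^{\varepsilon-1}$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:independence}]
Divide the formula of Theorem~\ref{thm:weighted} by $q^d-q^{d-1}$. Trivial
$H$ gives Theorem~\ref{thm:main}; for its last assertion, note that
$q^{1/40}\ge p^{20}$ when $r\ge800$. General $H$, with $\varepsilon=1$, gives
Theorem~\ref{thm:independence}.
\end{proof}

\section{Some consequences}\label{sec:consequences}

We use the following theorem of Landesman and Levy \cite[\S1.2]{LL}. Let $H$
be a finite abelian group of odd order. If $q$ is odd, prime to $\#H$, and
larger than a constant depending only on $H$, then
\begin{equation}\label{eq:LL}
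\lim_{\substack{d\to\infty\\ d\text{ odd}}}\Av_d\,\#\Sur(\Cl_f,H)
=\#\bigl(\textstyle\bigwedge^2H\bigr)[q-1].
\end{equation}

\begin{corollary}\label{cor:moments}
Let $H$ be a finite abelian group of odd order with $p^2\nmid\#H$. There is
an integer $r_0$, depending only on the prime-to-$p$ part of $H$, such that
\eqref{eq:LL} holds for $q=p^r$ whenever $r\ge r_0$.

In particular, let $n$ be odd with $p^2\nmid n$. For sufficiently large fixed
$r$, the average of $\#\Cl_f[n]$ over imaginary fields tends to the number of
divisors of $n$.
\end{corollary}

\begin{proof}
We need only consider $H=\Z/p\Z\times H'$ with $p\nmid\#H'$. Then
$\bigwedge^2H=\bigwedge^2H'$ and
\[
\#\Sur(\Cl_f,H)=(\#\Cl_f[p]-1)\,\#\Sur(\Cl_f,H').
\]
By M\"obius inversion, $\#\Sur(\Cl_f,H')$ is a fixed linear combination of
the numbers $\#\Hom(\Cl_f,H'')$ for subgroups $H''\subset H'$. Take
$r>40\,C(H'')$ for all of them. Theorem~\ref{thm:independence} then gives
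\[
\Av_d\,\#\Sur(\Cl_f,H)=\Av_d\,\#\Sur(\Cl_f,H')+o(1).
\]
After enlarging $r_0$, we may apply \eqref{eq:LL} to $H'$. The last assertion
follows from $\#\Cl_f[n]=\sum_{a\mid n}\#\Sur(\Cl_f,\Z/a\Z)$.
\end{proof}

\begin{corollary}\label{cor:indivisibility}
Fix $q=p^r$ with $r\ge800$. The proportion of $f\in\mathcal P(\F_q)$ with
$p\nmid\#\Cl_f$ is at least
\[
1-\frac1{p-1}-O(p^{-d})\quad(d\text{ odd}),\qquad
1-\frac1{p(p-1)}-O(p^{-d})\quad(d\text{ even}).
\]
\end{corollary}

\begin{proof}
The quantity $\#\Cl_f[p]-1$ is nonnegative, and it is at least $p-1$ when
$p\mid\#\Cl_f$. Apply Theorem~\ref{thm:main}.
\end{proof}

For odd $d$, the conjectured proportion is $\prod_{i\ge1}(1-p^{-i})$. The
limiting lower bound above differs from it by $O(p^{-3})$, with an absolute
implied constant.

\begin{remark}
The argument depends on the fact that fixing one class $u$ imposes $g$
conditions on about $2g$ coefficients, which leaves fibers of large
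dimension. A surjection onto a $p$-group of order $p^a$ imposes $ag$
conditions, so this is no longer so when $a\ge2$. The higher moments of the
$p$-part would require cancellation in the sum over the classes as well.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Ach} J.~D. Achter, \emph{The distribution of class groups of
function fields}, J. Pure Appl. Algebra \textbf{204} (2006), 316--333.

\bibitem{BBD} A.~Beilinson, J.~Bernstein and P.~Deligne, \emph{Faisceaux
pervers}, Ast\'erisque \textbf{100} (1982).

\bibitem{BS} B.~Bhatt and A.~K. Singh, \emph{The $F$-pure threshold of a
Calabi--Yau hypersurface}, Math. Ann. \textbf{362} (2015), 551--567.

\bibitem{Bom} E.~Bombieri, \emph{On exponential sums in finite fields, II},
Invent. Math. \textbf{47} (1978), 29--39.

\bibitem{CEZB} B.~Cais, J.~S. Ellenberg and D.~Zureick-Brown, \emph{Random
Dieudonn\'e modules, random $p$-divisible groups, and random curves over
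finite fields}, J. Inst. Math. Jussieu \textbf{12} (2013), 651--676.

\bibitem{Can} D.~G. Cantor, \emph{Computing in the Jacobian of a
hyperelliptic curve}, Math. Comp. \textbf{48} (1987), 95--101.

\bibitem{CL} H.~Cohen and H.~W. Lenstra, Jr., \emph{Heuristics on class
groups of number fields}, Lecture Notes in Math. 1068, Springer, 1984, 33--62.

\bibitem{DH} H.~Davenport and H.~Heilbronn, \emph{On the density of
discriminants of cubic fields. II}, Proc. Roy. Soc. London Ser. A
\textbf{322} (1971), 405--420.

\bibitem{Del} P.~Deligne, \emph{La conjecture de Weil. II}, Publ. Math.
IH\'ES \textbf{52} (1980), 137--252.

\bibitem{Ell} J.~S. Ellenberg, \emph{Recent progress around Cohen--Lenstra
heuristics}, S\'eminaire Bourbaki, Exp.~1251 (2026), arXiv:2606.06024.

\bibitem{EVW} J.~S. Ellenberg, A.~Venkatesh and C.~Westerland,
\emph{Homological stability for Hurwitz spaces and the Cohen--Lenstra
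conjecture over function fields}, Ann. of Math. \textbf{183} (2016), 729--786.

\bibitem{FM} W.~Fulton and R.~MacPherson, \emph{A compactification of
configuration spaces}, Ann. of Math. \textbf{139} (1994), 183--225.

\bibitem{GTW} D.~Garton, J.~L. Thunder and C.~Weir, \emph{The distribution of
$a$-numbers of hyperelliptic curves in characteristic three},
arXiv:2403.00120.

\bibitem{SGA7} A.~Grothendieck, P.~Deligne and N.~Katz, \emph{Groupes de
monodromie en g\'eom\'etrie alg\'ebrique} (SGA~7), Lecture Notes in Math.
288 and 340, Springer, 1972--1973.

\bibitem{Hei} J.~Heintz, \emph{Definability and fast quantifier elimination
in algebraically closed fields}, Theoret. Comput. Sci. \textbf{24} (1983),
239--277.

\bibitem{IK} A.~Iarrobino and V.~Kanev, \emph{Power sums, Gorenstein
algebras, and determinantal loci}, Lecture Notes in Math. 1721, Springer, 1999.

\bibitem{KatzSing} N.~M. Katz, \emph{Estimates for ``singular'' exponential
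sums}, Int. Math. Res. Not. (1999), 875--899.

\bibitem{KatzBetti} N.~M. Katz, \emph{Sums of Betti numbers in arbitrary
characteristic}, Finite Fields Appl. \textbf{7} (2001), 29--44.

\bibitem{LL} A.~Landesman and I.~Levy, \emph{The Cohen--Lenstra moments over
function fields via the stable homology of non-splitting Hurwitz spaces},
arXiv:2410.22210.

\bibitem{Ros} M.~Rosen, \emph{The Hilbert class field in function fields},
Exposition. Math. \textbf{5} (1987), 365--378.

\bibitem{SawinShort} W.~Sawin, \emph{Square-root cancellation for sums of
factorization functions over short intervals in function fields}, Duke Math.
J. \textbf{170} (2021), 997--1026.

\bibitem{SawinWaring} W.~Sawin, \emph{The asymptotic in Waring's problem over
function fields via a singular locus in the circle method}, arXiv:2412.14053.

\bibitem{XX} X.~Xia and J.~Xu, \emph{Geometric monodromy of double covers of
$\PP^n$ branched along hyperplane arrangements}, arXiv preprint, December 2025.

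\end{thebibliography}
\end{document}
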